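# Complex structures on simply connected six-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed simply connected almost complex 6-manifold with $b_2>0$ admits a complex structure. More precisely, an almost complex structure on such a manifold is homotopic to an integrable one if its first Chern class is primitive or twice a primitive class. Each of these homotopy classes contains effective families of complex structures of arbitrarily large dimension.

## 1. Introduction

Yau conjectured that every closed almost complex manifold of real dimension at least six admits a complex structure [Ya, Problem 52]. Simply connected 6-manifolds are classified [Wa, Ju, Zh], but complex structures have been known only on special families of them.

- The classical examples include $S^3\times S^3$ [CE], its connected sums [Fr, LT], twistor spaces [Ta] and Kato's threefolds [Ka]. Okonek and Van de Ven studied which cubic forms occur [OV].
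- In 2026, Alpöge and Claude constructed a complex structure on $S^6$ [AC]; see also [En]. This led to complex structures on $S^2\times S^4$ [GFL, LLZ] and on a rational homology sphere with torsion [Wg].
- LeBrun showed that $S^2\times K3$ has complex structures with unbounded Chern numbers [L1] and with unboundedly many moduli [L2]. Catanese had found unbounded moduli in non-simply-connected examples [Ca]. Viaclovsky recently found them on $S^6$ and $\mathbb{CP}^3$ [Vi].

We prove a general existence theorem.

**Theorem A.** *Let $J$ be an almost complex structure on a closed simply connected smooth 6-manifold $M$. If $c_1(J)$ is primitive or twice a primitive class, then $J$ is homotopic to an integrable complex structure.*

**Corollary B.** *A closed simply connected almost complex 6-manifold admits a complex structure if $b_2>0$, or if its homology is torsion-free.*

LeBrun's phenomenon holds in the same generality as Theorem A, and inside a single homotopy class.

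**Theorem C.** *In the situation of Theorem A, for every $N$ there is a holomorphic family of complex structures homotopic to $J$, over an $N$-dimensional polydisc, whose Kodaira–Spencer map is everywhere injective.*

These results apply, for example, to every homotopy $\mathbb{CP}^3$ and to the product of $S^2$ with any closed simply connected smooth 4-manifold. Among simply connected 6-manifolds, they leave Yau's conjecture open only when $H_2$ is finite and nonzero. The complex structure on $S^6$ is used only for the case $M=S^6$ of Corollary B.

**Method.** We glue explicit threefolds along neighbourhoods of lines, following Kato [Ka]. This produces a threefold with the required characteristic numbers, but with a free fundamental group and too much second homology. We then replace elliptic curves by Hopf surfaces, as in the work of Kato and Tsuji [Ka, Ts]. Each replacement kills one loop and one homology class.

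Preparing these surgeries lowers both $\chi(\mathcal O)$ and $c_1^3$. LeBrun's pulled-back twistor families compensate for the first loss. A new family $G_m$ compensates for the second: it has fixed Betti numbers, and its $c_1^3$ grows quadratically in $m$, while the cost of killing its homology grows only linearly.

## 2. Topological reduction

Homology has integer coefficients. We use two classical results on closed oriented simply connected 6-manifolds [Wa, Ju, Zh].

**(T1)** The first Chern class is a bijection from homotopy classes of positively oriented almost complex structures to integral lifts of $w_2$.

**(T2)** If two such manifolds have $H_3=0$, then their homology is torsion-free, and every isomorphism of $H^2$ preserving the cubic form, $p_1$ and $w_2$ is induced by an orientation-preserving diffeomorphism.

*Proof of Corollary B from Theorem A.* Suppose $b_2>0$. If $w_2=0$, take $c_1$ to be twice a primitive class. Otherwise an integral lift of $w_2$ is an odd multiple of a primitive class, and that primitive class also lifts $w_2$. Apply (T1) and Theorem A.

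If $b_2=0$ and the homology is torsion-free, then $M=\#_g(S^3\times S^3)$ [Wa]. This is complex by [AC, En] for $g=0$, by [CE] for $g=1$, and by [Fr, LT] for $g\ge2$. ∎

**Lemma 2.1.** *The manifold $M$ is obtained by surgery on disjoint 2-spheres in a closed simply connected 6-manifold $M_0$ with $H_3(M_0)=0$.*

*Proof.* If $H_3(M)\neq0$, choose $\alpha\in H_3(M)$ that is either primitive of infinite order or nonzero and torsion. By the theorems of Hurewicz and Whitney, $\alpha$ is represented by an embedded sphere. Its normal bundle is trivial because $\pi_2SO(3)=0$.

Surgery on this sphere gives a simply connected manifold with $H_3=\alpha^\perp/\langle\alpha\rangle$. After finitely many steps $H_3=0$. The inverse surgeries are on 2-spheres, and can be made disjoint by general position. ∎

Fix $M_0$, put $H=H_2(M_0)$, and let $\sigma_1,\dots,\sigma_s\in H$ be the classes of the spheres. Then $H_2(M)=H/\langle\sigma_j\rangle$. So $c_1(J)$ defines a homomorphism $c:H\to\mathbb Z$ which lifts $w_2(M_0)$, kills the $\sigma_j$, and has image $\mathbb Z$ or $2\mathbb Z$. Fix $e_0\in H$ with $c(e_0)=2$.

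We view elements of $H$ as linear functions on $H^*=\operatorname{Hom}(H,\mathbb Z)$. Let $\mathcal P$ be the group of integer-valued polynomials $P$ on $H^*$ of degree at most three with $P(-c-x)=-P(x)$. Let $\mathcal P_0$ be the subgroup where $P(0)=0$. By the spin$^c$ index theorem, $\mathcal P$ contains
$$P_M(x)=\int_{M_0}\Big(\tfrac16(x+\tfrac c2)^3-\tfrac1{24}\,p_1\,(x+\tfrac c2)\Big).$$
This polynomial determines the cubic form and $p_1$ of $M_0$.

## 3. Analytic tools

Threefolds are compact connected complex manifolds. All those below have torsion-free $H_1$, so $H^2=\operatorname{Hom}(H_2,\mathbb Z)$.

### Curves

A rational curve is a nonconstant map $u:\mathbb P^1\to X$. It is *free* if $u^*T_X$ is globally generated, and *very free* if $u^*T_X$ is ample. We use the following standard facts [Ko, II.1, II.3, II.7], [GHS, §2]. Their proofs are local deformation theory and apply to any complex threefold.

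**(D1)** Let $u:C\to X$ be a map from a compact nodal curve, and let $Z$ be an effective divisor in the smooth locus of $C$. If $H^1(u^*T_X(-Z))=0$, then $u$ extends over every small deformation of $(C,Z)$, and $u|_Z$ can be kept fixed or perturbed arbitrarily.

Suppose in addition that $C$ is smooth, $u|_Z$ is an embedding, and $H^1(u^*T_X(-Z-p-q))=0$ for all $p,q$. Then a general deformation fixing $u|_Z$ is an embedding, and away from $Z$ it misses any given curve.

**(D2)** A tree of free curves can be deformed, as a tree, to miss finitely many given points and curves, and to have no component inside a given divisor.

**(D3)** Attach disjoint smooth free rational curves to a smooth rational curve, at sufficiently many general points and in general normal directions. The union deforms to a free rational curve.

When forming nodal curves, we insert constant components wherever attaching points coincide.

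### Markings

A *marking* of a threefold $X$ is a homomorphism $\varphi:H_2(X)\to H$ with $c\circ\varphi=c_1(X)$. Write $\chi(y)=\int_Xe^y\operatorname{td}(X)$, and put $P_X(x)=\chi(\varphi^*x)$. Then $P_X\in\mathcal P$.

For elements of $H$ with $c(\kappa)=0$, $c(f)=1$, $c(e)=2$ and $c(\lambda)=4$, define
$$\Phi(\kappa)=\binom{\kappa+1}3,\qquad T(e)=\binom{e+2}3,\qquad \Lambda(\lambda)=\binom{\lambda+3}3,$$
$$B(f,\lambda)=(\lambda+1)\binom{f+1}2-2\binom{f+1}3 .$$
If the line in $\mathbb P^3$ is marked by $\lambda$, then $P_{\mathbb P^3}=\Lambda(\lambda)$. Blowing up a point, with a line in the exceptional plane marked by $e$, subtracts $T(e)$.

For the blow-up of a smooth rational curve $\Gamma$, with exceptional divisor $D$, Riemann–Roch gives
$$\chi(y-tD)=\chi(y)-(y\cdot\Gamma+1)\binom{t+1}2+\deg N_\Gamma\binom{t+1}3. \tag{1}$$
Hence blowing up a line in $\mathbb P^3$, with exceptional fibre marked by $f$, subtracts $B(f,\lambda)$. Flopping a $(-1,-1)$-curve marked by $\kappa$ subtracts $\Phi(\kappa)$.

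### Twisting along a rational curve

Let $C\subset X$ be a smooth rational curve with normal bundle $\mathcal O(a)^2$, where $a\ge0$. The blow-up $X_1$ of $C$ has exceptional divisor $\Delta=C\times\mathbb P^1$. Its normal bundle has degree $a$ on $h=C\times\{\mathrm{pt}\}$.

Let $\Gamma\subset\Delta$ be the graph of a map $g:C\to\mathbb P^1$ of degree $a+1$. Blow up $\Gamma$ to obtain $X_2$, with exceptional divisor $D$. The strict transform of $\Delta$ now has normal degree $-1$ on $h$. By the Fujiki–Nakano criterion [FN], it can be blown down along $h$. We call the resulting smooth threefold $X^+\supset X\setminus C$ the *twist* of $X$.

**Lemma 3.1.**

*(a) Twisting preserves $\pi_1$ and $b_3$, and $H_2(X^+)=H_2(X)\oplus\mathbb Z\varepsilon$ with $c_1(\varepsilon)=2$.*

*(b) Suppose $X$ is marked and $\varphi[C]=(a+1)e_0$. Extend the marking by $\varphi(\varepsilon)=e_0$. Then $P_{X^+}=P_X-(a+2)T(e_0)$.*

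*(c) Let $E$ be a smooth curve with normal bundle $N$, meeting $C$ exactly at $p_1,\dots,p_n$, with tangents distinct from those of $C$. Its normal bundle in $X_1$ is the subsheaf $N'\subset N$ of sections whose value at each $p_j$ lies in the image of $T_{p_j}C$.*

*Suppose $\Gamma$ contains the $n$ points of $E\cap\Delta$. Then $E$ embeds in $X^+$ with class $[E]-n\varepsilon$, and its normal bundle $V\subset N'$ satisfies*
$$N/V\cong\bigoplus_{j=1}^n\mathcal O_E/\mathfrak m_{p_j}^2. \tag{2}$$
*The subsheaves $V\subset N'$ satisfying (2) correspond bijectively to the choices of derivatives of $g$ at the $p_j$.*

*Proof.* (a) Blowing up or down along a rational curve preserves $\pi_1$ and $b_3$. We have $H_2(X_2)=H_2(X)\oplus\mathbb Zf\oplus\mathbb Zf'$, where $f$ is the pulled-back fibre class of $\Delta\to C$ and $f'$ is the fibre class of $D$. The contracted class is $[C]-af-(a+1)f'$. Take $\varepsilon=f+f'$. The pullback of $c_1(X^+)$ is $c_1(X)-2D$, so $c_1(\varepsilon)=2$.

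(b) The marking sends $f$ to $0$ and $f'$ to $e_0$. Apply (1) with $t=x(e_0)$, $y\cdot\Gamma=(a+1)t$ and $\deg N_\Gamma=2a+1$. The change is $-(a+2)\binom{t+2}3$.

(c) Each blow-up makes an elementary modification of the normal bundle, keeping the direction tangent to the centre. In $X_1$ the curve is transverse to $\Delta$, so in $X_2$ it misses the contracted surface.

The fibre of $N'$ at $p_j$ is the tangent plane of $\Delta$. The kernel of its map to the fibre of $N$ is the direction tangent to the fibre of $\Delta\to C$. A second modification in that direction would give $N(-p_j)$ locally. All other directions give cyclic quotients of length two, and they are exactly the possible tangents of a graph. ∎

### Replacing an elliptic curve by a Hopf surface

We use the following theorem of Il'yashenko and Pyartli, which extends Arnold's theorem for surfaces; see [IP] and [GS, Theorem 1.1].

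**Linearization theorem.** *Let $E$ be an elliptic curve. For all $(L_1,L_2)$ outside a null set in $\operatorname{Pic}^0(E)^2$, the following holds. In any embedding of $E$ in a threefold with normal bundle $L_1\oplus L_2$, a neighbourhood of $E$ is biholomorphic to a neighbourhood of the zero section.*

The null set is where a Diophantine condition fails. The splitting hypothesis of [GS] is automatic here, because $H^1(L_j^{-1})=0$. We call $L_1\oplus L_2$ *good* if the conclusion holds and $L_1^iL_2^j$ is nontrivial for all $(i,j)\ne(0,0)$.

**Lemma 3.2.** *Let $N$ be a rank two bundle of degree $2n>0$ on $E$ such that $N\otimes L$ is globally generated for every $L\in\operatorname{Pic}^0(E)$. Let $\mathcal Q$ be the variety of subsheaves $V\subset N$ satisfying (2) for some distinct points $p_j$. Then almost every $V\in\mathcal Q$ is good.*

*Proof.* The variety $\mathcal Q$ is smooth and irreducible. Any $L_1\in\operatorname{Pic}^0(E)$ is a subbundle of $N$, because a general section of $N\otimes L_1^{-1}$ has no zeros. Let $V\subset N$ be the inverse image of
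$$L_2=(N/L_1)\big(-2\textstyle\sum p_j\big).$$
Then $V\in\mathcal Q$, and $V\cong L_1\oplus L_2$ when $L_1\ne L_2$.

Vary $L_1$ and the $p_j$. This shows that the classifying morphism from the Zariski-open semistable locus of $\mathcal Q$ to $\operatorname{Sym}^2\operatorname{Pic}^0(E)$ is dominant. The preimage of a null set is therefore null. ∎

**Lemma 3.3 (Hopf surgery).** *Let $E\subset X$ be an elliptic curve with good normal bundle, and let $\gamma\subset E$ be a nonseparating simple loop. There is a threefold containing $X\setminus E$ as an open subset which is obtained smoothly from $X$ by two surgeries near $E$. The first is on $\gamma$. The second is on a 2-sphere that is homologous to $E$ in the trace of the first.*

*Proof.* Write $E=\mathbb C^*/\tau^{\mathbb Z}$ with $|\tau|>1$, so that $\gamma$ is isotopic to the unit circle. The normal bundle is the quotient of $\mathbb C^*\times\mathbb C^2$ by
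$$(z,w_1,w_2)\mapsto(\tau z,\mu_1w_1,\mu_2w_2).$$
Multiplying $w_j$ by a power of $z$, we arrange $|\mu_j|<1$. Define $a_j>0$ by $|\mu_j||\tau|^{a_j}=1$. The function $\psi=\sum|z|^{2a_j}|w_j|^2$ is invariant.

For small $\eta>0$, identify a neighbourhood of $E$ with $\{z\ne0,\ \psi\le\eta\}/\mathbb Z$. Replace it by $\{w\ne0,\ \psi\le\eta\}/\mathbb Z$, where now $z=0$ is allowed. The action on $\{w\neq0\}$ is free and proper, and the two pieces agree where $z$ and $w$ are both nonzero.

The flow $(\tau^tz,\mu_1^tw_1,\mu_2^tw_2)$ identifies the old and new pieces with
$$S^1\times\{|z|=1,\ |w|^2\le\eta\}\quad\text{and}\quad S^1\times\{|z|\le1,\ |w|^2=\eta\}.$$
So the result is a compact complex manifold, and the trace of the operation is the round handle $S^1\times D^2\times D^4$. Dividing $S^1$ into two arcs splits it into a 2-handle attached along $\gamma$ and a 3-handle. The attaching sphere of the 3-handle is $E$ compressed along the core of the 2-handle. ∎

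## 4. Blocks and Klein sums

A *standard line* is a curve with a neighbourhood isomorphic to that of a line in $\mathbb P^3$. A *web* in $X$ is a finite collection of free rational curves which has connected union and generates $H_2(X)$.

A *block* is a threefold with $H_2$ free and $b_3=0$, together with a standard line $\ell$ of primitive class and a web containing $\ell$. For a marked block put
$$\bar P_X=P_X-\Lambda(\varphi[\ell]).$$

By (D2), a web can be moved off any given curves disjoint from $\ell$. We can keep $\ell$ in the web, because two nearby lines are both met by a third nearby line.

In a smooth projective rational threefold, very free curves pass through any two points, and through any point in any direction [Ko, IV.3]. So if $H_2$ is generated by smooth rational curves, (D3) gives a web containing any prescribed free curves. Webs also push forward under birational morphisms, by (D2).

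It follows that blow-ups of $\mathbb P^3$ at points or along a line are blocks, as are their flops and twists. We call $\mathbb P^3$ blown up at one point a *point block*. Its web consists of $\ell$ and one line through the point.

### The Klein sum

This operation is due to Kato [Ka]. In a block, choose homogeneous coordinates $[z:w]$ near $\ell$, with $z,w\in\mathbb C^2$, such that:

- $\ell=\{w=z\}$;
- the chart contains $\{|w|\le2|z|\}$;
- the line $\{w=0\}$ misses the web.

For this it suffices to take $\{w=0\}$ to be a general line close to $\ell$.

Given two blocks, remove $\{|w|\le\frac\delta2|z|\}$ from each, with $\delta$ so small that the webs survive. Identify the collars $\{\frac\delta2|z|<|w|<2|z|\}$ by $[z:w]\mapsto[w:\delta z]$. Call the result $X_1\,\natural\, X_2$.

In the first chart the two distinguished lines are $w=z$ and $w=\delta z$. Both meet the line $w=\operatorname{diag}(1,\delta)z$, which lies in the collar. We call it the *bridge*.

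**Lemma 4.1.** *The threefold $X_1\natural X_2$ is a block, with line $\ell_1$ and with web consisting of the two webs and the bridge. We have*
$$\pi_1=\pi_1(X_1)*\pi_1(X_2),\qquad H_2=\big(H_2(X_1)\oplus H_2(X_2)\big)/\langle\ell_1-\ell_2\rangle .$$
*Markings that agree on the two lines combine, and then $\bar P_{X_1\natural X_2}=\bar P_{X_1}+\bar P_{X_2}$.*

*Proof.* Removing a curve changes neither $\pi_1$ nor $H_2$, and the collar is homotopy equivalent to $S^2\times S^3$. Van Kampen and Mayer–Vietoris give the two formulas.

Cut both blocks along $|w|=\sqrt\delta\,|z|$. The two discarded tubes glue together to form $\mathbb P^3$. Computing with connections that agree on the collars, we find that the characteristic numbers of the sum are those of $X_1\sqcup X_2$ minus those of $\mathbb P^3$. This gives the formula for $\bar P$. For the Euler number it gives $b_3=0$. ∎

## 5. Three families of blocks

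If $c_1(X)$ is even and $c(e)=2$, the *diagonal marking by $e$* is $\varphi(\alpha)=\frac12c_1(\alpha)\,e$. Then $P_X$ is an odd cubic polynomial in $e+1$. Comparing leading coefficients and values at $e=0$ gives
$$P_X=\chi(\mathcal O_X)\,\Lambda(2e)+\big(\tfrac18c_1^3-8\chi(\mathcal O_X)\big)\,T(e). \tag{3}$$

### Loops

**Proposition 5.1.** *For each $r\ge1$ there is a block $W_r$ with $c_1$ even, $b_2=4$, $\chi(\mathcal O)=1-r$, and $\pi_1$ free of rank $r$. Each free generator is represented, up to conjugacy, by a loop around a cycle of four very free curves of the web.*

*Proof.* Blow up $\mathbb P^3$ at general points $p_1,p_2,p_3,q_1,\dots,q_r$. The standard Cremona transformation centred at $p_1,p_2,p_3,q_i$ shows that a general twisted cubic through these four points is a standard line $\ell_i'$. Its class is $3\ell-e_{p_1}-e_{p_2}-e_{p_3}-e_{q_i}$, where $e_p$ is the class of a line in the exceptional plane over $p$.

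Choose general lines $\ell,\ell_1,\dots,\ell_r$, and very free curves $R_i$ joining $\ell_i$ to $\ell'_i$. Include all these curves in a web. For each $i$, glue a collar around $\ell_i$ to one around $\ell'_i$ as in the Klein sum.

The proof of Lemma 4.1 applies. Each gluing adds a free generator to $\pi_1$ and subtracts the Chern numbers of $\mathbb P^3$. In $H_2$ it imposes $\ell_i=\ell'_i$, which eliminates $e_{q_i}$. So $H_2$ has basis $\ell,e_{p_1},e_{p_2},e_{p_3}$. The Euler number is $10-2r$, so $b_3=0$. The $i$th cycle consists of $\ell_i$, the bridge, $\ell_i'$ and $R_i$. ∎

### Large holomorphic Euler characteristic

The next block is a Kummer version of LeBrun's threefolds [L1, L2].

**Proposition 5.2.** *For each $k\ge2$ there is a simply connected block $Z_k$ with $c_1$ even, $b_2=k+22$ and $\chi(\mathcal O)=2k+2$.*

*Proof.* The sections
$$(\alpha+\bar\beta t^k,\ \beta-\bar\alpha t^k),\qquad(\alpha,\beta)\in\mathbb C^2,$$
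give a real-linear trivialization of $\mathcal O(k)^2\to\mathbb P^1$. Call them *flat*. Dividing by those with $\alpha,\beta\in\mathbb Z[i]$ gives a family of complex tori. It is the pullback of the twistor family of a flat 4-torus by $t\mapsto t^k$.

Blow up the sixteen 2-torsion sections and divide by $\pm1$. This gives a smooth K3 fibration $\pi:Z\to\mathbb P^1$, with exceptional divisors $D_1,\dots,D_{16}$ and $K_{Z/\mathbb P^1}=\pi^*\mathcal O(-2k)$. Thus $Z$ is simply connected, $H_2(Z)\cong\mathbb Z^{23}$, $b_3=0$, and $c_1$ is even. Since $R^2\pi_*\mathcal O=\mathcal O(2k)$, we have $\chi(\mathcal O_Z)=2k+2$.

The connected open set $Z^\circ=Z\setminus\bigcup D_i$ is covered by flat sections $\sigma$. Each has a neighbourhood isomorphic to that of the zero section in $\mathcal O(k)^2$. So any two points of $Z^\circ$ are joined by a chain of free curves. To find a web, it therefore suffices to generate $H_2(Z)$ by free curves.

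Perturb a 2-torsion section so that it meets its original position exactly once, with a different tangent. The resulting curve in $Z$ is free. Its class is $[\sigma]$ minus the class of the curve $D_i\cap\pi^{-1}(t)$. This accounts for those sixteen classes.

Any other smooth rational curve in a fibre of $\pi$ meets $Z^\circ$. Attach perturbed flat sections to it and apply (D3). Its class is then a difference of free classes.

It remains to see that smooth rational curves in fibres generate the K3 lattice. That lattice is generated by classes of square $-2$. The period of such a class is a section of $\mathcal O(2k)$, so it vanishes on some fibre, and there the class lies in the Picard group. Every $(-2)$-class in the Picard group of a K3 surface is carried to the class of a smooth rational curve by reflections in such curves [Hu, Chapter 8]. It is therefore an integral combination of them. So $Z$ has a web.

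Finally, let $Z_k$ be the blow-up of $Z$ at $k-1$ points of a general flat section. The strict transform $\ell$ of that section has the neighbourhood of the zero section in $\mathcal O(1)^2$, so it is a standard line. It is primitive because it is a section. Nearby sections through exactly one of the points are free, and supply the new homology classes. ∎

### Large $c_1^3$

**Proposition 5.3.** *For odd $m\ge1$ there are simply connected blocks $G_m$ with $c_1$ even and*
$$b_2=15,\qquad\chi(\mathcal O)=1,\qquad c_1^3=8m^2-24 .$$
*Their webs can be indexed by one finite set so that:*

*(i) every web curve has $c_1$-degree $O(m)$;*

*(ii) $H_2(G_m)$ has a basis containing $[\ell]$ whose members are integral combinations of web curves with coefficients independent of $m$.*

*Proof.* **The model.** Let $Y=Y_m$ be the quotient of $(\mathbb C^2\setminus0)^2\times\mathbb P^1$ by
$$(v,w,\xi)\sim(\alpha v,\ \beta w,\ (\beta/\alpha)^{2m}\xi),\qquad\alpha,\beta\in\mathbb C^*.$$
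This is the bundle $\mathbb P(\mathcal O\oplus\mathcal O(2m,-2m))$ over $S=\mathbb P^1\times\mathbb P^1$. It has sections $D_0=\{\xi=0\}$ and $D_\infty=\{\xi=\infty\}$. The group $PGL_2(\mathbb C)$ acts simultaneously on $v$ and $w$. Define a continuous function $\rho:Y\to[0,\infty]$ by
$$\rho^2=\frac{|\xi|^{1/m}|v_2|^2+|w_2|^2}{|\xi|^{1/m}|v_1|^2+|w_1|^2}.$$
The element $\operatorname{diag}(1,t)$ multiplies $\rho$ by $|t|$. The involution $\iota\in PGL_2(\mathbb C)$ that exchanges the two coordinates sends $\rho$ to $1/\rho$.

The set $A=\{\rho=0\}$ is the chain of three rational curves
$$\{\xi=0,\ w_2=0\},\qquad\{v_2=w_2=0\},\qquad\{\xi=\infty,\ v_2=0\}.$$
Their classes form a basis of $H_2(Y)$.

On the part of $\mathbb P^3$ where $v$ and $w$ are nonzero, the map $[v:w]\mapsto(v,w,1)$ is the quotient by $[v:w]\mapsto[\zeta v:w]$, $\zeta^{2m}=1$. For $a,b>0$, the line $\{v_2=aw_1,\ w_2=bv_1\}$ lies in that part and is disjoint from its nontrivial translates. It therefore gives a standard line $\ell(a,b)\subset Y$. On this line $\rho$ lies between $a$ and $b$. It has bidegree $(1,1)$ over $S$, so its class is primitive.

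**The quotient.** The fixed locus of $\iota$ consists of the four fibres over its fixed points in $S$. Let $Y'$ be the blow-up of these fibres, divided by $\iota$. It contains a copy of $\{\rho<1\}$.

Let $S'$ be the minimal resolution of $S/\iota$, and let $F_1,F_2$ be the fibre classes of its two maps to $\mathbb P^1/\iota$. Then $S'$ is toric, $b_2(S')=6$, $F_1F_2=2$ and $-K_{S'}=F_1+F_2$. Moreover
$$Y'=\mathbb P_{S'}\big(\mathcal O\oplus\mathcal O(mF_1-mF_2)\big).$$
The class $c_1(Y)$ is even, and so is $c_1(Y')$ because $m$ is odd. For $\mathbb P(\mathcal O\oplus L)$ over a surface, $c_1^3=6K^2+2L^2$. So $(c_1^3,\chi(\mathcal O),c_3)$ equals
$$(48-16m^2,\,1,\,8)\ \text{ for }Y,\qquad(24-8m^2,\,1,\,16)\ \text{ for }Y'.$$

The map $H_2(A)\to H_2(Y')$ is split injective. Indeed, it preserves the fibre class, and the other two components of $A$ project to $F_1$ and $F_2$. The $\iota$-invariant rulings of $S$ give curves in $S'$ whose intersection numbers with $(F_1,F_2)$ are $(1,0)$ and $(0,1)$.

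**The gluing.** First let $m=1$. Translates $g_iA$ are disjoint when the points $g_i[1:0]\in\mathbb P^1$ are distinct. Composing with $\operatorname{diag}(1,t)$ for small $t$, we find $g_1,g_2,g_3\in PGL_2(\mathbb C)$ for which the sets $g_i\{\rho\le1\}$ are disjoint.

Choose a web of $Y$ which misses the $g_iA$, and contains a fibre $f$ and the lines $g_i\ell(\frac12,\frac12)$. Choose a web of $Y'$ which misses $A$ and contains $\ell(\frac12,\frac12)$. We may assume that no web curve lies in $D_0\cup D_\infty$.

For small $\delta$, glue three copies of $Y'\setminus\{\rho\le\delta\}$ to $Y\setminus\bigcup g_i\{\rho\le\delta\}$. On the $i$th collar $\{\delta<\rho<1\}$ use the map $g_i\circ\operatorname{diag}(1,\delta)\circ\iota$. The webs survive, and the lines $g_i\ell(\frac12,2\delta)$ join them. This defines $G_1$.

The map $\xi\mapsto\xi^m$ from $Y_1$ to $Y_m$ is equivariant and preserves $\rho$. So the same $g_i$ and $\delta$ define $G_m$, together with a finite holomorphic map $q:G_1\to G_m$. We take $\ell=g_1\ell(\frac12,\frac12)$.

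**Topology.** By the scaling action, each collar is homotopy equivalent to $Y\setminus(A\cup\iota A)$. It is thus simply connected, with second homology $H_2(Y)$. The pieces are likewise homotopy equivalent to complements of curves in $Y$ and $Y'$.

Hence $G_m$ is simply connected, and $H_2(G_m)$ is the sum of three copies of $H_2(Y')$ amalgamated over $H_2(Y)$. This group is free of rank $3+3\cdot4=15$ and contains $H_2(Y)$ as a direct summand. In particular $[\ell]$ is primitive and $c_1$ is even.

As in Lemma 4.1, the Chern numbers of $G_m$ are those of $3Y'-2Y$. This gives $(c_1^3,\chi(\mathcal O),c_3)=(8m^2-24,\,1,\,32)$, and hence $b_3=0$.

**Uniformity.** As the web of $G_m$ take the curves $q\circ R$, for $R$ in the web of $G_1$, together with the reduced image $f_m$ of $f$. These curves are free, since $dq$ is generically invertible along each $R$ and $f_m$ has trivial normal bundle. Property (i) follows from
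$$q^*c_1(G_m)=c_1(G_1)+(m-1)(D_0+D_\infty).$$

We have $H_2(G_m)=\mathbb Zf_m\oplus D_0^\perp$, with $[\ell]\in D_0^\perp$. On each piece, $q_*$ is an isomorphism modulo the fibre class. So $q_*$ maps $D_0^\perp\subset H_2(G_1)$ isomorphically onto $D_0^\perp\subset H_2(G_m)$. This proves (ii), and shows that the chosen curves generate $H_2(G_m)$. ∎

## 6. Realizing the polynomials

Let $\mathcal P'\subset\mathcal P_0$ be the subgroup generated by all $T(e)$ and $\Phi(\kappa)$. Fix a basis $\kappa_1,\kappa_2,\dots$ of $\ker c$.

**Lemma 6.1.** *If $c(H)=2\mathbb Z$, then $\mathcal P'=\mathcal P_0$. If $c(H)=\mathbb Z$, then $\mathcal P_0/\mathcal P'$ is finite and is generated by the $B(f,\lambda)$.*

*Proof.* Suppose $c(H)=2\mathbb Z$. Use the coordinates $y_0=e_0+1$ and $y_i=\kappa_i$. Then $\mathcal P$ consists of the odd integer-valued polynomials in $y$ of degree at most three. Writing $\Phi(y)=(y^3-y)/6$, we have $T(e)=\Phi(e+1)$.

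The cubic part of $P\in\mathcal P_0$ is an integral combination of the monomials $y_i^3/6$, $y_i^2y_j/2$ and $y_iy_jy_k$. Evaluating $P$ on two basis vectors and on their sum shows that the coefficients of $y_i^2y_j/2$ and $y_iy_j^2/2$ have the same parity.

We can therefore remove the cubic part by subtracting multiples of $\Phi(y_i+y_j+y_k)$, then of $\Phi(y_i\pm y_j)$, then of $\Phi(y_i)$. All these lie in $\mathcal P'$. What remains is an integral linear form in $y$. It has no $y_0$ term, because it vanishes at $x=0$. Finally, $\kappa=\Phi(2\kappa)-8\Phi(\kappa)$ lies in $\mathcal P'$.

Now suppose $c(H)=\mathbb Z$. The first case, applied to the lattice $c^{-1}(2\mathbb Z)$, shows that $\mathcal P'$ spans $\mathcal P_0\otimes\mathbb Q$. So the index is finite.

Choose $t\in H$ with $c(t)=1$, and write $P\in\mathcal P_0$ as
$$P=A_0+A_1t+A_2\binom{t+1}2+A_3\binom{t+1}3 .$$
Here $A_j$ is an integer-valued polynomial in the $\kappa_i$ of degree at most $3-j$. Let a bar denote the substitution $\kappa_i\mapsto-\kappa_i$. The symmetry of $P$ says that
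$$A_3=A_2+\bar A_2,\qquad A_1=A_0+\bar A_0 .$$
In particular, $A_1$ is an integral quadratic form. For $\kappa,\kappa'\in\ker c$ we have
$$B(t,4t)-T(2t)=\binom{t+1}2+2\binom{t+1}3,$$
$$B(t+\kappa,\lambda+\kappa')-B(t+\kappa,\lambda)=\kappa'\binom{t+1}2+\kappa\kappa't+\kappa'\binom{\kappa+1}2 .$$
Using these we can arrange $A_2=0$, hence $A_3=0$, and then $A_1=0$. The remainder is an odd integer-valued polynomial in the $\kappa_i$. It lies in $\mathcal P'$ by the first case. ∎

**Proposition 6.2.** *Every element of $\mathcal P_0$ equals $\bar P_X$ for some simply connected marked block $X$ with $\varphi[\ell]=2e_0$.*

*Proof.* Let $\mathcal S$ be the set of polynomials so realized. It is closed under addition by Lemma 4.1. Point blocks show that it contains every $-T(e)$.

We can also use a block $X$ whose line is marked by any $\lambda$ with $c(\lambda)=4$. Write $\lambda=6e_0-e_1-e_2-e_3-e_4$ with $c(e_i)=2$. Blow up $\mathbb P^3$ at four general points marked by the $e_i$, and attach $X$ along a standard twisted cubic through them. Keep an ordinary line, marked by $2e_0$, as the distinguished line. This shows that
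$$\bar P_X-\textstyle\sum_{i=1}^4 T(e_i)\in\mathcal S. \tag{4}$$

By (3), the block $G_5$ diagonally marked by $e$ has $\bar P=14T(e)$. Put $e'=2e_0-e$, and apply (4) with $(e_1,\dots,e_4)=(e_0,e_0,e',e')$. We get
$$14T(e)-2T(e')-2T(e_0)\in\mathcal S .$$
Add the same expression with $e$ and $e'$ exchanged, and add $14T(e_0)$. This gives $12T(e)+12T(e')+10T(e_0)\in\mathcal S$. Adding point blocks now gives $T(e)\in\mathcal S$.

Blow up two points marked by $e_0$ and $e_0-\kappa$, and flop the line joining them. Since $\mathcal S$ contains all $T(e)$, this gives $-\Phi(\kappa)\in\mathcal S$. As $\Phi$ is odd, $\mathcal P'\subset\mathcal S$.

If $c(H)=\mathbb Z$, apply (4) to the blow-up of a line. This gives $-B(f,\lambda)\in\mathcal S$. A submonoid of a finite group is a subgroup, so Lemma 6.1 completes the proof. ∎

## 7. Proof of Theorem A

Write $T=T(e_0)$, $\Lambda=\Lambda(2e_0)$ and $\chi_0=P_M(0)$.

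### Step 1. Assembling the blocks

Form the Klein sum of point blocks marked by $e_0$ and by all the $e_0\pm\kappa_i$. Let $Q$ and $Q_i^\pm$ be the web lines through the corresponding points. If $c(H)=\mathbb Z$, also add the blow-up of a line. The marking is now surjective.

By Proposition 6.2 we can add one more summand to obtain a simply connected block $X_0$ with
$$\bar P_{X_0}=P_M-\chi_0\Lambda .$$

All further summands are diagonally marked by $e_0$. Let $F$ be one of the following two blocks, both with $b_2=3$:

- the sum of two point blocks, for which $\bar P_F=-2T$;
- a point block twisted along a line through the point (so $a=0$), for which $\bar P_F=-3T$.

Put
$$X'=X_0\ \natural\ F\ \natural\ (j\text{ point blocks})\ \natural\ Z_k\ \natural\ W_r,\qquad X=X'\,\natural\, G_m .$$
Then $b_2(X)=b_2(X_0)+j+k+40$, which depends on neither $r$ nor $m$. Set
$$r_0=b_2(X)+1-\operatorname{rank}H,\qquad r=r_0+s .$$
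By (3) and Lemma 4.1,
$$P_X\equiv P_M+(2k+2-r-\chi_0)\Lambda\pmod{\mathbb ZT}.$$
The coefficient of $\Lambda$ is $k-j$ plus a constant. Choose $k\ge2$ and $j\ge0$ to make it vanish.

Now $P_X=P_M+(m^2+\nu)T$, where the integer $\nu$ is independent of $m$. Choose $F$ to make $\nu$ even. This fixes $X'$, and for every odd $m$ we have
$$P_X=P_M+(2d+1)T,\qquad d=\tfrac12m^2+O(1). \tag{5}$$

### Step 2. Choosing homology classes

Call a class in $H_2(X)$ *uniform* if it is an integral combination of web curves with coefficients independent of $m$. The subgroup $K=\varphi^{-1}(\mathbb Ze_0)$ has rank $r_0$.

Start with $Q+2\sum_{R\ne Q}R$, summed over the web. Its image under $\varphi$ lies in $\mathbb Ze_0\oplus\ker c$. Since $\varphi(Q_i^\pm)=e_0\mp\kappa_i$, we can add nonnegative multiples of the $Q_i^\pm$ to obtain a class $\omega\in K$. All curves of $G_m$ already lie in $K$, so $\omega$ is uniform.

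Let $\theta$ be intersection with the exceptional plane met by $Q$. It is $1$ on $Q$ and $0$ on all other web curves. Hence $K=\mathbb Z\omega\oplus(K\cap\ker\theta)$. By Proposition 5.3(ii), the second summand has a uniform basis $\beta_2,\dots,\beta_{r_0}$.

For $1\le i\le s$, choose $\beta_{r_0+i}\in H_2(X')$ with $\varphi(\beta_{r_0+i})=\sigma_i$. For a large integer $b$ independent of $m$, put
$$\alpha_1=\omega,\qquad\alpha_i=\beta_i+b\,\omega\quad(2\le i\le r).$$
Each $\alpha_i$ is uniform and involves every web curve with a positive coefficient. The first $r_0$ of them form a basis of $K$.

Write $c_1(\alpha_i)=2n_i$. The $n_i$ are positive integers, and Proposition 5.3(i) gives
$$n:=\textstyle\sum_i n_i=O(m). \tag{6}$$
By (5) and (6), we can fix $m$ so large that $d\ge2n+2$.

### Step 3. Constructing elliptic curves

Fix $i$. Precompose each web curve with a cover of $\mathbb P^1$ whose degree is its coefficient in $\alpha_i$. Join these curves along a connected graph whose only cycle is the $i$th cycle of Proposition 5.1. We obtain a map $u$ of class $\alpha_i$ from a nodal curve of arithmetic genus one.

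Let $Z$ consist of one smooth point on each of three of the four very free curves of the cycle. Then $H^1(u^*T_X(-Z))=0$. To see this, add the components one at a time, closing the cycle with the fourth very free curve. Each of the four is twisted down by at most two points, and every other component by at most one.

By (D1), $u$ deforms to a map from a smooth elliptic curve with the same vanishing. Every line bundle quotient of $u^*T_X$ then has degree at least three. By Serre duality, $H^1(u^*T_X\otimes L)=0$ for every line bundle $L$ of degree at least $-2$.

Applying (D1) again, we obtain disjoint embedded elliptic curves $E_1,\dots,E_r$ of classes $\alpha_1,\dots,\alpha_r$. They have the following properties, all stable under small deformations.

- The normal bundle of $E_i$ has degree $2n_i$ and satisfies the hypothesis of Lemma 3.2.
- A nonseparating simple loop $\gamma_i\subset E_i$ is conjugate to the $i$th free generator of $\pi_1(X)$.
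- $E_i$ meets a fixed tube $U=\{|w|<|z|\}$ around $\ell$. Here we use standard coordinates in which $\ell=\{w=0\}$.

### Step 4. Making the normal bundles good

Call a smooth rational curve $C\subset U$ of degree $d$ *adapted* if:

- it meets each $E_i$ in exactly $n_i$ points, with tangents distinct from those of $E_i$;
- $H^1(T_X|_C(-2\sum p_j))=0$, where $p_1,\dots,p_n$ are all these points.

We first construct an adapted curve. Choose the points $p_j$ in $U\setminus\ell$, and join each to $\ell$ by a line in $U$. Form a comb whose teeth are double covers of these lines and whose handle is a cover of $\ell$ of degree $d-2n\ge2$. Let $t_j$ be a point of the $j$th tooth over $p_j$.

The bundle $u^*T_X(-2\sum t_j)$ is globally generated on the teeth. On the handle all its summands have degree at least two. So its $H^1$ vanishes even after twisting down by three points of the handle. By (D1), the comb deforms to an adapted curve.

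Given any adapted curve, (D1) lets us move the $p_j$ along the $E_i$ and vary the tangents of $C$ there, all independently. So the subsheaves $N_i'$ of Lemma 3.1(c) sweep out an open set. By Lemma 3.2:

(∗) *After an arbitrarily small deformation of an adapted curve, each $N_i'$ contains a good subsheaf $V_i$ satisfying (2).*

Apply (∗). Since $H^1(V_i)=0$, also $H^1(N_i')=0$. By Kodaira's stability theorem [Kod], the strict transforms of the $E_i$ in the blow-up of $C$ persist when $C$ is deformed. Thus every curve near $C$ is adapted to some small deformations of the $E_i$.

A general rational curve of degree $d\ge3$ in $\mathbb P^3$ has normal bundle $\mathcal O(2d-1)^2$ [GhS, EV]. We may therefore assume that $C$ has this normal bundle. This condition is open, so it survives when we apply (∗) once more, to the deformed $E_i$.

Choose affine coordinates on both factors of $\Delta=C\times\mathbb P^1$ in which the $n$ points of $\Delta\cap\bigcup E_i$ are finite. By Lemma 3.1(c), the $V_i$ prescribe the value and derivative of $g$ at $n$ points. Since $d\geq n$, there is a polynomial $g$ of degree exactly $2d$ with these jets.

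Twist along $C$ using $g$, with $a=2d-1$. We have $\varphi[C]=2d\,e_0$, so Lemma 3.1(b) and (5) give
$$P_{X^+}=P_M .$$
The curves $E_i\subset X^+$ are disjoint and have good normal bundles. Their classes are $\alpha_i-n_i\varepsilon$.

The map $\alpha\mapsto\alpha-\frac12c_1(\alpha)\varepsilon$ is an isomorphism from $K$ onto the kernel of $\varphi:H_2(X^+)\to H$. Hence
$$[E_1],\dots,[E_{r_0}]\ \text{ is a basis of }\ker\varphi,\qquad\varphi[E_{r_0+i}]=\sigma_i\quad(1\le i\le s). \tag{7}$$

### Step 5. Identifying the manifold

Perform Hopf surgery on every pair $(E_i,\gamma_i)$. This gives a compact complex threefold $\widehat X$.

Let $N$ be the smooth manifold obtained from $X^+$ by all $r$ surgeries on the loops $\gamma_i$, followed by the first $r_0$ surgeries on 2-spheres. Let $W$ be the trace of these surgeries.

The $\gamma_i$ normally generate $\pi_1(X^+)$ and form a basis of $H_1(X^+)$. So the 2-handles kill $\pi_1$ without changing $H_2$. By (7), the 3-handles kill exactly $\ker\varphi$. Seen from $N$, the handles have indices four and five. Hence $N$ and $W$ are simply connected, and
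$$H_2(N)=H_2(W)=H .$$

The Euler number of $X^+$ is $2-2r+2b_2(X^+)$. The surgeries change it by $2r-2r_0$, giving $2+2\operatorname{rank}H$. So $b_3(N)=0$. Since $H$ is free, $H_3(N)=0$.

Every $x\in H^*$ defines a class on $W$. Also $w_2(W)\equiv c$, because this holds on $H_2(X^+)$, which surjects onto $H_2(W)$. By bordism invariance and the equality $P_{X^+}=P_M$, the cubic form, $p_1$ and $w_2$ of $N$ agree with those of $M_0$. By (T2) there is an orientation-preserving diffeomorphism $N\to M_0$ inducing the identity of $H$.

By (7), $\widehat X$ is obtained from $N$ by surgery on disjoint 2-spheres in the classes $\sigma_1,\dots,\sigma_s$. In a simply connected 6-manifold, such a collection is determined up to isotopy by its homology classes. The framings are unique, since $\pi_2SO(4)=0$. We thus get an orientation-preserving diffeomorphism $\widehat X\to M$ inducing the identity of $H/\langle\sigma_i\rangle$.

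The group $H_2(\widehat X)$ is generated by cycles in $X^+\setminus\bigcup E_i$, where the complex structure is unchanged. So $c_1(\widehat X)$ corresponds to $c_1(J)$. By (T1), the complex structure of $\widehat X$ is homotopic to $J$. ∎

## 8. Proof of Theorem C

In Step 4, the polynomials $g$ with the prescribed jets form a manifold of dimension $2d+1-2n$. By (5) and (6), this dimension tends to infinity with $m$. Let $\mathcal B$ be a polydisc in this manifold.

The twists form a holomorphic family over $\mathcal B$. It contains the products $E_i\times\mathcal B$, and their normal bundles $V_i$ do not depend on $g$.

**Hopf surgery can be done in the family.** Since $V_i$ is good, both $H^0$ and $H^1$ vanish for the bundles
$$T_{E_i}\otimes S^pV_i^*\quad(p\ge1),\qquad V_i\otimes S^pV_i^*\quad(p\ge2).$$
So there is a unique formal linearization inducing the identity on $E_i$ and on $V_i$, and its coefficients depend holomorphically on $g$. By the linearization theorem, it converges for each $g$.

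Use a finite cover of $E_i$ by relatively compact charts. For each integer $R$, consider the set of $g$ for which the coefficients of order $p$ are bounded by $R^p$ for all $p\geq 1$. These sets are closed and cover $\mathcal B$. By Baire's theorem, one of them has interior.

After shrinking $\mathcal B$, the linearizations are therefore jointly holomorphic, and Lemma 3.3 applies to the whole family. We obtain a proper holomorphic submersion $\widehat{\mathcal X}\to\mathcal B$ whose fibres are complex structures on $M$ homotopic to $J$. It contains the product $X^\circ\times\mathcal B$, where $X^\circ=X\setminus(C\cup\bigcup E_i)$.

**The Kodaira–Spencer kernel has dimension at most 18.** A tangent vector $\dot g$ is in the kernel exactly when it has a holomorphic lift along the fibre. On $X^\circ$ such a lift has the form $\partial_{\dot g}+v$, where $v$ is a holomorphic vector field on $X^\circ$.

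We claim that $v=0$ forces $\dot g=0$. Take local coordinates $(t,y,z)$ on the blow-up of $C$ in which $\Delta=\{z=0\}$ and $\Gamma=\{z=0,\ y=g(t)\}$. The function $(y-g(t))/z$ is holomorphic on $\widehat{\mathcal X}$ near a general point of $D$. Its derivative along $\partial_{\dot g}$ is $-\dot g(t)/z$, which is holomorphic there only if $\dot g=0$.

So the kernel has dimension at most $h^0(X^\circ,T_X)$. The connected manifold $X^\circ$ contains a standard line $\ell$. Expanding vector fields along it gives
$$h^0(X^\circ,T_X)\le\sum_{p\ge0}h^0\big(\ell,\ T_X|_\ell\otimes S^pN_\ell^*\big)=7+8+3=18 .$$

Pass to an open subset of $\mathcal B$ on which $h^1$ of the tangent bundle of the fibre is constant. There the Kodaira–Spencer map is a map of holomorphic vector bundles. It is everywhere injective on a small polydisc complementary to its kernel at one point. This polydisc has dimension at least $2d-2n-17$, which tends to infinity with $m$. ∎
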